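\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Positive solutions with zero initial data]{Positive solutions with zero initial data for semilinear heat equations with Sobolev exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct positive solutions of $\partial_tu-\Delta u=|u|^{\alpha-1}u$, $\alpha=\frac{d+2}{d-2}$, $d\ge5$, which are classical for $t>0$ and tend to zero as $t\to0$ in every supercritical Lebesgue space. This extends the non-uniqueness theorem of Haraux and Weissler to the Sobolev exponent, where their self-similar solution does not exist. Uniqueness fails in the same way for every bounded datum, in $\R^d$ and in smooth bounded domains. More generally, for $\alpha=\frac{n+2}{n-2}$ with an integer $5\le n\le d$, the zero datum generates a nontrivial classical solution in $L^q(\R^d)$ if and only if $q<\alpha+1$. The solutions consist of infinitely many Aubin--Talenti bubbles which emerge from a Cantor set and expand in pairs.
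\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and setting of the problem}
We study the uniqueness of solutions to
\begin{equation}\label{NLH}
\begin{cases}
\partial_tu-\Delta u=|u|^{\alpha-1}u,&(t,x)\in(0,T]\times\Omega,\\
u=0,&(t,x)\in(0,T]\times\partial\Omega,\\
u(0)=\varphi\in L^q(\Omega),
\end{cases}
\end{equation}
where $\alpha>1$, $1\le q<\infty$, $d\ge3$, and $\Omega$ is either $\R^d$ or a smooth bounded domain of $\R^d$. The Fujita exponent, the Sobolev exponent and the scale-critical Lebesgue exponent are
\[
\alpha_F:=1+\frac2d,\qquad \alpha_S:=\frac{d+2}{d-2},\qquad q_c:=\frac{d(\alpha-1)}2 .
\]

\begin{defi}[Classical $L^q$-solution]
A function $u\in C([0,T];L^q(\Omega))$ with $u(0)=\varphi$ is a classical $L^q$-solution of \eqref{NLH} if, for every $\tau>0$, it is a bounded classical solution on $[\tau,T]\times\overline\Omega$.
\end{defi}

If $q>q_c$ or $q=q_c>1$, then \eqref{NLH} has a unique local classical $L^q$-solution, by Weissler \cite{Wei} and Brezis and Cazenave \cite{BC}. We refer to \cite[Section 15]{QS} for an account of this theory.

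The basic example in the supercritical case $q<q_c$ is due to Haraux and Weissler \cite{HW}. For $\Omega=\R^d$ and $\alpha_F<\alpha<\alpha_S$ they found a positive self-similar solution with a rapidly decaying profile. It tends to zero in $L^q$ as $t\to0$ for every $q<q_c$, so that uniqueness fails even for $\varphi=0$. Baras \cite{Bar} proved non-uniqueness in a ball, again for $\alpha<\alpha_S$. The doubly critical case $q=q_c=1$ is studied by Torebek \cite{Tor}.

For $\alpha\ge\alpha_S$ a Pohozaev identity excludes rapidly decaying profiles; see \cite{EK}. Self-similar solutions with slowly decaying profiles still produce non-uniqueness below the Joseph--Lundgren exponent. See Souplet and Weissler \cite{SW}, and Glogi\'c, Hofmanov\'a, Lange and Luongo \cite{GHLL}, who obtain it in $L^q$ for every $q<q_c$. These results require an initial singularity of the form $c|x|^{-2/(\alpha-1)}$. They leave open whether the conclusion of \cite{HW}, for the zero datum or for any bounded datum, holds at $\alpha=\alpha_S$.

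Our first aim is to show that it does when $d\ge5$. Our second aim is to find the exact range of $q$ for the supercritical powers which are Sobolev exponents of a lower dimension $n\ge5$.

\subsection{Non-uniqueness and its optimality}
Let $n\le d$ be an integer and put $m:=d-n$. If $m\ge1$, we write the points of $\R^d$ as $(x',x'')\in\R^{n-1}\times\R^{m+1}$, and we call a set or a function \emph{symmetric} if it is invariant under orthogonal transformations of $x''$. If $m=0$, every set and every function is called symmetric.

\begin{thm}[Non-uniqueness]\label{t:main}
Let $5\le n\le d$ and $\alpha=\frac{n+2}{n-2}$. Let $\Omega$ and $\varphi\in L^\infty(\Omega)$ be symmetric, and let $\bar u$ be the local bounded solution with initial datum $\varphi$. Then there exist $T>0$ and a function $v$ with the following properties.
\begin{itemize}
\item[(i)] {\rm(Positivity)} $v>0$ in $(0,T]\times\Omega$, and $\bar u+v$ is a bounded classical solution on $[\tau,T]\times\overline\Omega$ for every $\tau>0$.
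\item[(ii)] {\rm(Initial value)} $v\in C([0,T];L^q(\Omega))$ and $v(0)=0$ for all $1\le q<\alpha+1$.
\item[(iii)] {\rm(Rate)} For $2\le q\le\alpha+1$,
\[
\|v(t)\|_{L^q(\Omega)}=t^{\frac n{2q}-\frac1{\alpha-1}+o(1)}\quad\text{as }t\to0 .
\]
\item[(iv)] {\rm(Singular set)} There is a compact set $\Sigma\subset\Omega$ of Hausdorff dimension $d-n$ such that $v(t)\to0$ uniformly outside every neighborhood of $\Sigma$ as $t\to0$.
\end{itemize}
\end{thm}

\begin{thm}[Uniqueness of the zero solution]\label{t:uniq}
Let $\alpha>1$ and $\alpha+1\le q<\infty$. Then $u=0$ is the only classical $L^q$-solution of \eqref{NLH} with $\varphi=0$.
\end{thm}

\begin{cor}\label{c:sharp}
Let $5\le n\le d$, let $\alpha=\frac{n+2}{n-2}$, and let $\Omega$ be symmetric, for instance $\R^d$ or a ball. Then \eqref{NLH} with $\varphi=0$ has a nontrivial local classical $L^q$-solution if and only if $q<\alpha+1$. In that case it has a positive one.
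\end{cor}

\begin{rem}
We comment on the scope of these results.
\begin{itemize}
\item[(a)] If $n=d$, then $\alpha=\alpha_S$, $\alpha+1=q_c$, and no symmetry is assumed. Thus every $\varphi\in L^q\cap L^\infty$ has more than one classical $L^q$-solution, for every $q<q_c$. The rate in (iii) is the self-similar one up to a factor $t^{o(1)}$.
\item[(b)] If $n<d$, then $\alpha>\alpha_S$ and the threshold $\alpha+1$ is smaller than $q_c$. For example, $\partial_tu-\Delta u=u^2$ in $\R^d$, $d\ge6$, has a positive classical $L^q$-solution with zero datum exactly when $q<3$.
\item[(c)] Theorem \ref{t:uniq} is a short application of Levine's concavity method \cite{Lev}. It is included to show that Theorem \ref{t:main} (ii) is optimal.
\item[(d)] We do not treat $n=3,4$, because our proof uses the square integrability of the bubble. Nor do we determine the threshold for the remaining powers $\alpha>\alpha_S$.
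\end{itemize}
\end{rem}

The mechanism is the following, say for $n=d$. Two positive bubbles of size $\lambda$ at distance $\ell\gg\lambda$ make each other expand, according to $\lambda\dot\lambda\approx c(\lambda/\ell)^{n-2}$. After they have grown by a large factor, one of them decays along its unstable manifold. The other then interacts with the survivor of a distant pair, and the process repeats. Going backward in time, the number of bubbles doubles at each stage while their size decreases much faster. A bubble has $L^q$ norm of order $\lambda^{n/q-(n-2)/2}$, so the solution tends to zero in $L^q$ for $q<\alpha+1$.

The modulation analysis of a fixed number of bubbles is well developed; see Cort\'azar, del Pino and Musso \cite{CDM} and Kim and Merle \cite{KM}. The orbit from the bubble to zero is known from \cite{FY,CMR}, and concentration of lower dimensional bubbles along a circle appears in \cite{DMW}. Expanding bubbles cause non-uniqueness for the harmonic map flow \cite{BDH,Top}, and an infinite cascade from small to large scales does so for the Navier--Stokes equations \cite{CP}. The main point here is to control an unbounded number of bubbles, half of which leave the soliton manifold at every stage.

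Section 2 contains the preliminaries. In Section 3 we define the approximate solution and estimate the nonlinear terms. Section 4 treats the linearized problem and the modulation equations. The theorems are proved in Section 5, and the auxiliary lemmas of Section 2 in the Appendix.

\section{Preliminaries}

Except in Lemma \ref{l:low} and in the proof of Theorem \ref{t:uniq}, we assume $5\le n\le d$ and put
\[
\alpha=\frac{n+2}{n-2},\qquad \mu:=\frac{n-2}2,\qquad \alpha_*:=\frac{2n}{n+2},\qquad\theta:=\min\{1,\alpha-1\}.
\]
Thus $\mu(\alpha-1)=2$, and $\alpha_*$ is the conjugate exponent of $\alpha+1$. We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$.

\subsection{Reduction of the problem}
We regard symmetric functions as functions of $x=(x',r)\in\R^n$, where $r=|x''|$ if $m\ge1$ and $r=x_n$ if $m=0$. Then $\Delta=\Delta_n+\frac mr\partial_r$, where $\Delta_n$ is the Laplacian of $\R^n$. After a translation and a dilation we may assume that $x_*:=(0,1)\in\Omega$. Fix a ball $D\subset\R^n$ centered at $x_*$, of radius at most $1/2$, with $\overline D\subset\Omega$. Fix $\zeta,\eta\in C_0^\infty(D;[0,1])$ with $\zeta=1$ near $x_*$ and $\eta=1$ on $\operatorname{supp}\zeta$.

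We denote by $\ip\cdot\cdot$ and $\|\cdot\|$ the inner product and the norm of $L^2(\Omega,r^mdx)$, and by $\|\cdot\|_p$ the norm of $L^p(D)$. The spaces $H^1$ and $H^2$ consist of the symmetric elements of $H^1_0(\Omega)$ and $H^2(\Omega)\cap H_0^1(\Omega)$. The Sobolev and Hardy inequalities in $D\subset\R^n$ give
\begin{equation}\label{sob}
\|w\|_{\alpha+1}+\big\||x-\xi|^{-1}w\big\|_2\lesssim\|w\|_{H^1},\qquad \|w\|_{\frac{2n}{n-4}}\lesssim\|w\|_{H^2}.
\end{equation}

Let $g(u):=|u|^{\alpha-1}u$. We shall solve
\begin{equation}\label{mod}
\partial_tv-\Delta v=f(v),
\end{equation}
where
\[
f(v):=\eta\,[g(\bar u+v_+)-g(\bar u)]+(1-\eta)\,[g(\bar u+\min\{v_+,1\})-g(\bar u)]\ge0 .
\]
If $v\ge0$, and $v\le1$ where $\eta<1$, then $\bar u+v$ solves the equation in \eqref{NLH}. Since $\bar u$ is bounded,
\begin{equation}\label{f1}
f(v)=\eta v_+^\alpha+f_1(v),\qquad |f_1(v)|\lesssim|v|+\one_{n=5}\,\eta|v|^{4/3}.
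\end{equation}

\subsection{The bubble and its unstable manifold}
The function $W(y):=(1+\frac{|y|^2}{n(n-2)})^{-\mu}$ solves $\Delta_nW+W^\alpha=0$, belongs to $L^2(\R^n)$, and satisfies $|y|^{2\mu}W(y)\to c_W>0$ as $|y|\to\infty$. Put
\[
L:=\Delta_n+\alpha W^{\alpha-1},\qquad \Phi_0:=\mu W+y\cdot\nabla W,\qquad\Phi_l:=\partial_lW\quad(1\le l\le n).
\]
We use the following known facts \cite{Rey,BE}: the quadratic form of $-L$ on $\dot H^1(\R^n)$ has Morse index one, and its kernel is spanned by $\Phi_0,\dots,\Phi_n$. Hence $L$ has exactly one positive eigenvalue $e_0$. We denote by $\Phi_{n+1}=\psi>0$ the corresponding eigenfunction, normalized in $L^2$. It decays exponentially together with its derivatives. The functions $\Phi_0,\dots,\Phi_{n+1}$ are orthogonal in $L^2(\R^n)$. Integration by parts gives
\begin{equation}\label{proj}
\int_{\R^n}\alpha W^{\alpha-1}\Phi_l\,dy=-\one_{l=0}\,\mu\int_{\R^n}W^\alpha dy\qquad(0\le l\le n).
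\end{equation}
We set $c_*:=\mu c_W\|\Phi_0\|_{L^2}^{-2}\int W^\alpha>0$.

\begin{lem}\label{l:coer}
There exist $c>0$ and $Y_0,\dots,Y_{n+1}\in C_0^\infty(\R^n)$ with $\int Y_l\Phi_{l'}=\delta_{ll'}$ such that, for all large $\rho$ and all $h\in H^1(B_\rho)$ orthogonal to every $Y_l$,
\[
\int_{B_\rho}\alpha W^{\alpha-1}h^2\le(1-c)\int_{B_\rho}|\nabla h|^2+C\rho^{-2}\|h\|^2_{L^{\alpha+1}(B_\rho)}.
\]
\end{lem}

\begin{lem}\label{l:U}
For every small $\delta>0$ there is a solution $0<U\le W$ of $\partial_sU=\Delta_nU+U^\alpha$ on $\R\times\R^n$ with the following properties.
\begin{itemize}
\item[(i)] For $s\le0$, the function $U-W+\delta e^{e_0s}\psi$ and its derivatives of order at most four are bounded by $C\delta^2e^{2e_0s}e^{-c|y|}$, with $C,c>0$ independent of $\delta$.
\item[(ii)] $|\nabla^kU(s,y)|\le C_\delta(1+s_++|y|^2)^{-\mu-k/2}$ for $k=0,1$.
\end{itemize}
\end{lem}

For $s\le0$ we define
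\[
Z_0:=\mu U+y\cdot\nabla U,\qquad Z_l:=\partial_lU\quad(1\le l\le n),\qquad Z_{n+1}:=-\frac{e^{-e_0s}}{\delta e_0}\partial_sU .
\]
By Lemma \ref{l:U} (i),
\begin{equation}\label{ZPhi}
U-W,\ Z_l-\Phi_l=O(\delta e^{e_0s}e^{-c|y|}),
\end{equation}
and the same holds for the derivatives of order at most two. Moreover,
\begin{equation}\label{Zexact}
\partial_sZ_{n+1}=(\Delta_n+\alpha U^{\alpha-1}-e_0)Z_{n+1}.
\end{equation}

\subsection{Upgrade of regularity}

\begin{lem}\label{l:reg}
For every $C_0$ there is $\ep_0>0$ with the following property. Let $\Omega'\subset\Omega$ be symmetric, and let $\Omega''$ be its $\rho$-neighborhood in $\Omega$. Let $v\in L^\infty(\tau-\rho^2,\tau;H^1(\Omega''))$ be symmetric, vanish on $\partial\Omega$, and satisfy $|\partial_tv-\Delta v|\le C_0(|v|+\eta|v|^\alpha)$. Suppose that, for some $M\ge0$,
\[
\sup_t\|(|v|-M)_+\|_{L^{\alpha+1}(D\cap\Omega'')}\le\ep_0,\qquad S:=\sup_t\|v\|_{L^2(\Omega'')}\le1 .
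\]
Then $|v|\le C(M,\rho)S$ on $(\tau-\rho^2/4,\tau)\times\Omega'$.
\end{lem}

\begin{lem}\label{l:low}
Let $1<\alpha\le q<\infty$. Let $v\in C([0,T];L^q(\Omega))$ with $v(0)=0$ be bounded on $[\tau,T]\times\Omega$ for every $\tau>0$, vanish on $\partial\Omega$, and satisfy $|\partial_tv-\Delta v|\lesssim|v|+|v|^\alpha$. Then $v\in C([0,T];L^p(\Omega))$ for $1\le p\le q$.
\end{lem}

\section{Approximate solution and nonlinear estimates}

\subsection{Scales and bubbles}
Let $j_0$ be a large integer. For $j\ge j_0$ put
\[
\sigma_j:=e^{-j^2},\quad R_j:=e^{j^{3/2}},\quad\ell_j:=\sigma_jR_j,\quad\ep_j:=R_j^{-\frac23},\quad\nu_j:=R_j^{-\frac23+\frac1{10n}}.
\]
We define times $t_j\downarrow0$ and an increasing function $\sigma(t)$ by
\begin{equation}\label{sigma}
\dot\sigma=c_*\sigma^{n-3}\ell_j^{2-n}\quad\text{on }I_j:=[t_{j+1},t_j],\qquad\sigma(t_j)=\sigma_j .
\end{equation}
This is possible because the lengths
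\[
|I_j|=\frac{\ell_j^{n-2}(\sigma_{j+1}^{4-n}-\sigma_j^{4-n})}{(n-4)c_*}
\]
are summable. We take $j_0$ so large that $\bar u$ is bounded on $[0,t_{j_0}]$.

When we work on $I_j$, we drop the index from $R_j,\ell_j,\ep_j,\nu_j$, while $\sigma$ always means $\sigma(t)$. Norms in time are taken over $I_j$. We write
\[
a\preceq b\quad\text{or}\quad a=\cO(b)\qquad\text{if }|a|\le e^{Cj}b .
\]
All constants are independent of $j$, $j_0$, and the parameters $J$ and $\gamma$ introduced below. The symbol $o(1)$ denotes a quantity which tends to zero as $j_0\to\infty$, uniformly in everything else. Thus $\cO(R^{-c})=o(1)$ for each $c>0$, and $\sigma$ is smaller than any fixed power of $R^{-1}$. In estimates with $\preceq$ we may interchange $\sigma$, $\sigma_j$ and $\sigma_{j\pm1}$, and also $R_j$ and $R_{j\pm1}$. Note that
\begin{equation}\label{scales}
\begin{gathered}
\ell^2\le|I_j|\preceq\sigma^2R^{2\mu},\qquad \dot\sigma\preceq\sigma^{-1}R^{2-n}\preceq\dot\sigma,\\
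2^j(\ell_j/\ell_{j-1})^{n-2}=o(1),\qquad \nu^{1+\theta}\le\ep R^{-1/n}.
\end{gathered}
\end{equation}

Fix $J\ge j_0$. The bubbles are indexed by the subsets $i\subset\{j_0,\dots,J\}$. With $\mathbf e_1$ the first coordinate vector, put
\[
x_i:=x_*+\Big(\sum_{j\in i}\ell_j\Big)\mathbf e_1,\qquad T_i:=t_{\max i},\qquad T_\emptyset:=t_{j_0}.
\]
Let $\cA_j$ be the family of subsets of $\{j_0,\dots,j\}$, so that $\#\cA_j\le2^j$. The bubbles $i\in\cA_j$ are called \emph{active} on $I_j$. The \emph{partner} $i'$ of $i\in\cA_j$ is the symmetric difference of $i$ and $\{j\}$. We have $|x_i-x_{i'}|=\ell_j$, and $|x_i-x_k|\ge\ell_{j-1}/2$ for all other $k\in\cA_j$.

Let $0<\gamma\le1/2$. We consider functions $p_i=(p_{i0},\dots,p_{in})=(\lambda_i,\xi_i)$ and $a_i$ in $H^1(t_{J+1},T_i)$ with $a_i(T_i)=0$, extended as constants for $t\ge T_i$. We also consider $w\in H^1_tL^2\cap L^2_tH^2$ on $(t_{J+1},t_{j_0})$.

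\begin{defi}[Auxiliary set]
The set $\cK$ consists of all $(p,a,w)$ such that, on each $I_j$ with $j_0\le j\le J$ and for all $i\in\cA_j$,
\begin{gather}
|\lambda_i-\sigma|\le\gamma\sigma,\qquad|\xi_i-x_i|\le\sigma,\qquad\|\dot p_i\|_{L^2_t}\le\nu,\label{K1}\\
\|a_i\|_{L^\infty_t}+\sigma_j^{-1}\|a_i\|_{L^2_t}+\sigma_j\|\dot a_i\|_{L^2_t}\le\sigma_j\nu,\label{K2}\\
\|w\|_{X_j}:=\|w\|_{L^\infty_tL^2}+\|w\|_{L^2_tH^1}\le\sigma_j\ep,\label{K3}\\
\|w\|_{L_t^\infty H^1}+\|w\|_{L^2_tH^2}+\|\partial_tw\|_{L^2_tL^2}\le\nu.\label{K4}
\end{gather}
\end{defi}

This is a closed bounded convex subset of a Hilbert space. It contains the point $p_i=(\sigma,x_i)$, $a=0$, $w=0$. Given an element of $\cK$, define
\[
y_i:=\frac{x-\xi_i}{\lambda_i},\quad s_i(t):=\int_{T_i}^t\frac{d\tau}{\lambda_i^2},\quad B_i:=\lambda_i^{-\mu}U(s_i,y_i),\quad A:=\sum_iB_i .
\]
Thus $B_i$ is close to a bubble until the time $T_i$ and decays afterward. For active $i$ and $0\le l\le n+1$, put
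\[
Z_{il}:=\zeta\lambda_i^{-\frac n2}Z_l(s_i,y_i),\quad Y_{il}:=r^{-m}\lambda_i^{-\frac n2}Y_l(y_i),\quad\omega_i:=\zeta\lambda_i^{-\frac n2}W(y_i).
\]
Then $|Z_{il}|+|Y_{il}|\lesssim\omega_i\lesssim\zeta B_i/\sigma$. Since $\lambda_i\le2\sigma$, we also have
\begin{equation}\label{Gamma}
e^{e_0s_i}\le\sigma^2\Gamma,\qquad\Gamma(t):=\sigma^{-2}\exp\Big(-\frac{e_0}4\int_t^{t_j}\sigma^{-2}\Big),\qquad\int_{I_j}\Gamma\le\frac4{e_0}.
\end{equation}
Finally, let $D_i:=\{|y_i|<\sqrt R\}$ for active $i$. These balls are disjoint.

\subsection{Interaction estimates}
Let $A^\flat$ be the sum of the inactive $B_k$, and put
\[
G(t):=\sigma_j^\mu(\ell^2+t-t_{j+1})^{-\mu},\qquad E:=A^\alpha-\sum_kB_k^\alpha=\sum_kB_k(A^{\alpha-1}-B_k^{\alpha-1}).
\]
All terms of the last sum are nonnegative.

\begin{lem}\label{l:inter}
The following estimates hold on $I_j$, for active $i$:
\begin{gather}
\sigma^\mu\|A\|_\infty+\sigma^{-1}\|A\|_2+\|\nabla A\|_2\preceq1,\qquad\int_{I_j}\|A^\flat\|_\infty^{\alpha-1}dt\lesssim1,\label{A}\\
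\|E\|_{\alpha_*}+\sigma\|E\|_2\preceq R^{-\mu-1},\qquad\ip E{\omega_i}\preceq\sigma^{-1}R^{2-n}.\label{E}
\end{gather}
Moreover, for $0\le l\le n$,
\begin{equation}\label{main}
\frac{\ip{\zeta E}{Z_{il}}}{\|\Phi_l\|_{L^2}^2}=-\one_{l=0}\,c_*\frac{\lambda_i^{\mu-1}\lambda_{i'}^\mu}{\ell^{2\mu}}+o(1)\dot\sigma+\cO(\sigma^2\Gamma\dot\sigma+\sigma^{\mu-1}G).
\end{equation}
\end{lem}

\begin{proof}
Let $\varrho(x)$ be the distance from $x$ to $\{x_k:k\in\cA_{j+1}\}$. These points are $\ell_{j+1}/2$-separated. If $\max k=j'\ge j+1$, then Lemma \ref{l:U} (ii) gives
\[
B_k\lesssim\sigma_{j'}^\mu(\sigma_{j'}^2+t-t_{j'}+|x-x_k|^2)^{-\mu}.
\]
If $j'\ge j+2$, then $t-t_{j'}\ge t-t_{j+1}+\ell_{j+1}^2$ and $\varrho(x_k)\le\ell_{j+1}$. There are at most $2^{j'}$ indices with $\max k=j'$. Hence the sum of all $B_k$ with $\max k\ge j+2$ is $\cO(\sigma^\mu(\ell^2+t-t_{j+1}+\varrho^2)^{-\mu})$. For these $k$ we also have $\|B_k\|_2\lesssim\sigma_{j'}$ and $\|\nabla B_k\|_2\lesssim(\sigma_{j'}/\sigma_{j+1})^\mu$.

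Let $x_k$, $k\in\cA_{j+1}$, be a point nearest to $x$, with the convention $B_k=0$ if $k\notin\cA_J$. The other points are at distance at least $\max\{\varrho,\ell_{j+1}/4\}$ from $x$. Therefore
\begin{equation}\label{env}
A\preceq\sigma^\mu(\sigma+\varrho)^{-2\mu},\qquad A-B_k\preceq\sigma^\mu(\ell+\varrho)^{-2\mu},
\end{equation}
and
\[
\|A^\flat\|_\infty\le C\sigma_{j+1}^\mu(\sigma_{j+1}^2+t-t_{j+1})^{-\mu}+\cO(G).
\]
Since $\mu(\alpha-1)=2$ and $\int_{I_j}G^{\alpha-1}\le R^{-2}$, we obtain \eqref{A}.

By \eqref{env},
\[
E\le\alpha A^{\alpha-1}(A-B_k)\preceq\sigma^{-\mu-2}(1+\varrho/\sigma)^{-4}(R+\varrho/\sigma)^{2-n}.
\]
The right side is at most $\sigma^{-\mu-2}R^{-\mu-1}(1+\varrho/\sigma)^{-\mu-3}$. This gives the first part of \eqref{E}. Next we integrate the bound against $\omega_i$. The region where $x_i$ is the nearest point contributes $\cO(\sigma^{-1}R^{2-n})$, and its part outside $D_i$ contributes $\cO(\sigma^{-1}R^{1-n})$. Elsewhere $\omega_i\preceq\sigma^{-n/2}(R+\varrho/\sigma)^{2-n}$, and the contribution is $\cO(\sigma^{-1}R^{-n})$. This proves the second part of \eqref{E}. It also shows that the complement of $D_i$ contributes $o(1)\dot\sigma$ to \eqref{main}.

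On $D_i$ we have $\zeta=1$, $r^m=1+o(1)$ and $(A-B_i)/B_i\preceq R^{-\mu}$. Hence $E=(1+o(1))\alpha B_i^{\alpha-1}(A-B_i)$ there. We separate the partner, the other active bubbles and the inactive ones. By \eqref{scales},
\[
A-B_i=(1+o(1))\,c_W\lambda_{i'}^\mu\ell^{-2\mu}+\cO(G)\quad\text{on }D_i .
\]
Changing variables to $y_i$ produces the factor $\lambda_i^{\mu-1}$. Now \eqref{main} follows from \eqref{proj}, \eqref{ZPhi} and \eqref{Gamma}.
\end{proof}

For distinct active $i,k$ we have $\ip{\omega_i}{\omega_k}\preceq R^{4-n}$. So the Gram matrix of the $\omega_i$ has bounded operator norm, and
\begin{equation}\label{bessel}
\sum_{i\in\cA_j}\ip{|h|}{\omega_i}^2\lesssim\|h\|^2\qquad(h\in L^2).
\end{equation}
In the same way, \eqref{ZPhi} gives
\begin{equation}\label{gram}
\begin{aligned}
\ip{Z_{il}}{Z_{kl'}}&=\delta_{ik}\big(\delta_{ll'}\|\Phi_l\|_{L^2}^2+O(\delta e^{e_0s_i})\big)+\cO(R^{4-n}),\\
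\ip{Z_{il}}{Y_{kl'}}&=\delta_{ik}\big(\delta_{ll'}+O(\delta)\big)+\cO(R^{2-n}).
\end{aligned}
\end{equation}
Here the factors $\zeta$ and $r^m$ cause errors $\cO(\sigma)$ only. If $l=n+1$, the error $\cO(R^{4-n})$ improves to $\cO(R^{2-n})$, because $Z_{n+1}$ decays exponentially. We now fix $\delta$ so small that both matrices in \eqref{gram} have uniformly bounded inverses.

Let $V:=\alpha(\zeta A)^{\alpha-1}$ and $\cL:=\Delta+V$. Since $(A^{\alpha-1}-B_i^{\alpha-1})\omega_i\lesssim\zeta E/\sigma$, it follows from \eqref{ZPhi} that
\begin{equation}\label{LZ}
\begin{aligned}
\cL Z_{il}&=\one_{l=n+1}\,e_0\lambda_i^{-2}Z_{il}+O(\Gamma\omega_i+\zeta E/\sigma)+P_{il},\qquad\|P_{il}\|\preceq\sigma^{-1},\\
\partial_tZ_{il}&=O\big((\Gamma+|\dot p_i|/\sigma)\,\omega_i\big).
\end{aligned}
\end{equation}
The term $P_{il}$ collects the errors due to the cutoff $\zeta$ and the drift $\frac mr\partial_r$. For $l=n+1$, the exact equation \eqref{Zexact} removes the terms containing $\Gamma$:
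\begin{equation}\label{S}
S_i:=(\cL-e_0\lambda_i^{-2}-\partial_t)Z_{i,n+1}=O\big(\zeta E/\sigma+(1+|\dot p_i|)\sigma^{-1-\frac n2}e^{-c|y_i|}\one_D\big).
\end{equation}

\subsection{Nonlinear estimates}
We look for a solution of \eqref{mod} of the form
\begin{equation}\label{ansatz}
v=\zeta A+z,\qquad z:=w+\sum_{i\in\cA_j}a_iZ_{i,n+1}\quad\text{on }I_j .
\end{equation}
It is continuous across the times $t_j$ because $a_i(T_i)=0$. We have
\[
\partial_t(\zeta A)=\zeta\Delta_nA+\zeta\sum_kB_k^\alpha-\sum_{i\in\cA_j}\sum_{l=0}^n\dot p_{il}Z_{il}.
\]
Hence \eqref{mod} is equivalent to
\begin{equation}\label{weq}
\partial_tw=\cL w+F+\sum_{i\in\cA_j}\Big(\sum_{l=0}^n\dot p_{il}Z_{il}+(e_0\lambda_i^{-2}a_i-\dot a_i)Z_{i,n+1}\Big),
\end{equation}
where $F:=\zeta E+F_1+F_2$ and
\begin{align*}
F_1&:=N+\sum_ia_iS_i,\qquad N:=\eta\,[(\zeta A+z)_+^\alpha-(\zeta A)^\alpha-Vz],\\
F_2&:=\Delta(\zeta A)-\zeta\Delta_nA+(\zeta^\alpha-\zeta)A^\alpha+f_1(v).
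\end{align*}

\begin{lem}\label{l:F}
For every element of $\cK$ we have, on $I_j$ and for active $i$,
\[
\|F_1\|_{L_t^2L^{\alpha_*}}+\sigma_j\|F_1\|_{L_t^2L^2}\preceq\sigma_j\nu^{1+\theta},\quad\int_{I_j}\ip{|F_1|}{\omega_i}\,dt\preceq\sigma_j\nu^2,\quad\|F_2\|\preceq1 .
\]
In particular, $\|F\|_{L^2_tL^2}\preceq\ep$.
\end{lem}

\begin{proof}
By \eqref{K2}--\eqref{K4},
\begin{equation}\label{z}
\sigma_j^{-1}\|z\|_{X_j}+\|z\|_{L^\infty_tH^1}+\|z\|_{L^2_tH^2}\preceq\nu .
\end{equation}
If $n\ge6$, then $|N|\lesssim\eta|z|^\alpha$ and $\zeta A|N|\lesssim\eta A^{\alpha-1}z^2$. If $n=5$, then $|N|\lesssim\eta(A^{\alpha-2}z^2+|z|^\alpha)$. In both cases H\"older's inequality, \eqref{sob} and \eqref{A} give
\[
\|N\|_{\alpha_*}\preceq\nu^\theta\|z\|_{H^1},\qquad\|N\|\preceq\nu^\theta\|z\|_{H^2},\qquad\ip{|N|}{\omega_i}\preceq\sigma^{-1}\|z\|_{H^1}^2 .
\]
By \eqref{z}, $N$ therefore satisfies the bounds claimed for $F_1$. Next, \eqref{S} and \eqref{E} yield
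\[
\|S_i\|_{\alpha_*}+\sigma\|S_i\|\preceq1+|\dot p_i|+\sigma^{-1}R^{-\mu-1}.
\]
The right side is $\cO(\nu)$ in $L^2(I_j)$. Combining this with the $L^\infty_t$ and $L^2_t$ bounds in \eqref{K2}, we obtain the estimates for $a_iS_i$. The bound for $F_2$ follows from \eqref{A}, \eqref{env}, \eqref{f1} and \eqref{z}. The last assertion follows from \eqref{E} and \eqref{scales}.
\end{proof}

\section{Linear estimates and modulation equations}

Fix an element of $\cK$, and with it $V$, $F$, $Z_{il}$ and $Y_{il}$. In this section we study the linear problem
\begin{equation}\label{lin}
\begin{cases}
\partial_t\phi=\cL\phi+F+\displaystyle\sum_{i\in\cA_j}\sum_{l=0}^{n+1}c_{il}(t)Z_{il}&\text{on }I_j,\\
\ip\phi{Y_{il}}=0\quad(i\in\cA_j,\ 0\le l\le n+1)&\text{on }I_j,
\end{cases}
\end{equation}
for $j_0\le j\le J$, with $\phi(t_{J+1})=0$. The constraints are preserved in time exactly when
\begin{equation}\label{c}
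\sum_{k,l'}c_{kl'}\ip{Z_{kl'}}{Y_{il}}=-\ip\phi{\cL Y_{il}+\partial_tY_{il}}-\ip F{Y_{il}}.
\end{equation}
By \eqref{gram}, this determines $c$ as an affine function of $\phi\in L^2$, with coefficients that are square integrable in time. Since $\cA_{j-1}\subset\cA_j$, we can solve successively on $I_J,I_{J-1},\dots$. Thus \eqref{lin} has a unique solution $\phi\in H^1_tL^2\cap L^2_tH^2$, $c\in L^2_t$.

\subsection{Energy estimate}
Put $K:=\max_{i\in\cA_j}\ip{|\phi|}{\omega_i}$. We split the integral at $|y_i|=\rho\ge1$ and use Hardy's inequality in the inner part. This gives
\[
K\lesssim\sigma\rho^{1/2}\|\phi\|_{H^1}+\rho^{-(n-4)/2}\|\phi\| .
\]
We also have $K\lesssim\|\phi\|$. Optimizing in $\rho$ gives the first of the following bounds, and the choice $\rho=R^{3/2}$ gives the second:
\begin{equation}\label{K}
K^2\lesssim\sigma\|\phi\|_{H^1}\|\phi\|,\qquad\|K\|_{L^2_t}\preceq\sigma_jR^{3/4}\|\phi\|_{X_j}.
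\end{equation}

\begin{prop}\label{p:lin}
If $j_0$ is large, then $\phi$ satisfies \eqref{K3} and \eqref{K4}, and $\|c_{il}\|_{L^2(I_j)}\preceq\ep$.
\end{prop}

\begin{proof}
We argue by induction from $j=J$ down to $j=j_0$. So we may assume that $\|\phi(t_{j+1})\|\le\sigma_{j+1}\ep_{j+1}$ and $\|\phi(t_{j+1})\|_{H^1}\le\nu_{j+1}$.

\emph{Step 1: Coercivity.} On $D_i$ we have $A-A^\flat\le(1+o(1))\lambda_i^{-\mu}W(y_i)$. Outside $\bigcup_iD_i$, the $L^{\alpha+1}$ norm of $A-A^\flat$ is $o(1)$. For any $\kappa>0$,
\[
A^{\alpha-1}\le(1+\kappa)(A-A^\flat)^{\alpha-1}+C_\kappa(A^\flat)^{\alpha-1}.
\]
We apply Lemma \ref{l:coer} with $\rho=\sqrt R$ on each $D_i$, sum over $i$, and fix $\kappa$ small. Since $2^jR^{-1}=o(1)$, we obtain
\begin{equation}\label{coer}
\ip{\cL\phi}\phi\le-c\|\phi\|_{H^1}^2+C\big(1+\|A^\flat\|_\infty^{\alpha-1}\big)\|\phi\|^2 .
\end{equation}

\emph{Step 2: The $L^2$ estimate.} Write $\phi=\phi^\perp+\sum\beta_{il}Z_{il}$, where $\phi^\perp$ is orthogonal to all $Z_{il}$. Testing with $Y_{il}$ and with $Z_{il}$, we infer from \eqref{bessel} and \eqref{gram} that
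\[
|\beta|+\|\phi\|\lesssim\|\phi^\perp\|\le\|\phi\|,\qquad|\beta|\preceq K,
\]
where $|\beta|$ is the Euclidean norm. The multipliers drop out of the identity
\[
\frac12\frac d{dt}\|\phi^\perp\|^2=\ip{\cL\phi+F}\phi-\sum_{i,l}\beta_{il}\Big(\ip\phi{\cL Z_{il}}+\ip{\phi^\perp}{\partial_tZ_{il}}+\ip F{Z_{il}}\Big).
\]
We insert \eqref{LZ}. By \eqref{gram}, $\ip\phi{Z_{i,n+1}}=\beta_{i,n+1}+b_i$, where
\[
|b_i|\le Ce^{e_0s_i}\sum_l|\beta_{il}|+\cO(R^{2-n})|\beta| .
\]
Completing the square, we get
\[
-\sum_i\frac{e_0}{\lambda_i^2}\beta_{i,n+1}\ip\phi{Z_{i,n+1}}\le C\sigma^{-2}\sum_ib_i^2\le\big(C\Gamma+\cO(\sigma^{-2}R^{4-2n})\big)\|\phi\|^2 .
\]
The terms of \eqref{LZ} containing $\Gamma$ contribute at most $C\Gamma\|\phi\|^2$, by \eqref{bessel}. Together with \eqref{coer}, \eqref{Gamma} and \eqref{A}, this shows that
\begin{equation}\label{energy}
\frac d{dt}\|\phi^\perp\|^2+c\|\phi\|_{H^1}^2\le\widetilde\Gamma\|\phi^\perp\|^2+Q,\qquad\int_{I_j}\widetilde\Gamma\lesssim1,
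\end{equation}
where $Q$ contains the remaining terms. Put $X:=\|\phi\|_{X_j}$. By \eqref{E}, \eqref{K} and Lemma \ref{l:F}, their norms in $L^1(I_j)$ are bounded as follows:
\[
\begin{array}{ll}
|\beta|\ip{|\phi|}{\zeta E/\sigma+|P_{il}|}:&\cO\big((R^{-1}+\sigma_j^{-1}|I_j|)X^2\big),\\[3pt]
\sigma^{-1}|\beta||\dot p_i|\ip{|\phi^\perp|}{\omega_i}\preceq\sigma^{-1}|\dot p_i|K^2:&\cO(\nu X^2),\\[3pt]
\ip{\zeta E}\phi\ \text{ and }\ \beta_{il}\ip{\zeta E}{Z_{il}}:&\cO\big(\sigma_j(R^{-1}+R^{3/4-\mu})X\big),\\[3pt]
\text{the terms with }F_1\text{ and }F_2:&\cO\big((\sigma_j\nu^{1+\theta}+|I_j|)X\big).
\end{array}
\]
Since $\mu\ge3/2$, it follows from \eqref{scales} that $\int_{I_j}|Q|\le o(1)(X^2+\sigma_j^2\ep^2)$. Gronwall's inequality applied to \eqref{energy} yields
\[
X^2\le C\sigma_{j+1}^2\ep_{j+1}^2+o(1)(X^2+\sigma_j^2\ep^2).
\]
Here $C$ is independent of $j$, whereas $\sigma_{j+1}/\sigma_j=o(1)$. Hence $X\le\sigma_j\ep$.

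\emph{Step 3: The $H^1$ estimate.} By \eqref{c},
\[
|c_{il}|\preceq\sigma^{-1}\|\phi\|_{H^1}+\sigma^{-1}|\dot p|\,\|\phi\|+\|F\| .
\]
Thus $\|c_{il}\|_{L^2_t}\preceq\ep$. By \eqref{env}, $\|V\phi\|\lesssim\|V\|_n\|\phi\|_{\alpha+1}\preceq\sigma^{-1}\|\phi\|_{H^1}$. Consequently $\|\partial_t\phi-\Delta\phi\|_{L^2_tL^2}\preceq\ep$. By maximal regularity, the left side of \eqref{K4} for $\phi$ is at most $C\nu_{j+1}+\cO(\ep)=o(1)\nu_j$.
\end{proof}

\subsection{Modulation equations}

\begin{prop}\label{p:mod}
For $i\in\cA_j$ and $0\le l\le n$ we have, on $I_j$,
\[
c_{il}=\one_{l=0}\,c_*\frac{\lambda_i^{\mu-1}\lambda_{i'}^\mu}{\ell^{2\mu}}+o(1)\dot\sigma+b_{il},\qquad\sup_{t,t'\in I_j}\Big|\int_t^{t'}b_{il}\Big|\preceq\sigma_jR^{-1/6}.
\]
\end{prop}

\begin{proof}
By \eqref{lin},
\[
\sum_{k,l'}c_{kl'}\ip{Z_{kl'}}{Z_{il}}=\frac d{dt}\ip\phi{Z_{il}}-\ip\phi{\cL Z_{il}+\partial_tZ_{il}}-\ip{\zeta E+F_1+F_2}{Z_{il}}.
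\]
By \eqref{gram}, \eqref{Gamma} and Proposition \ref{p:lin}, the left side differs from $\|\Phi_l\|_{L^2}^2c_{il}$ by a function whose norm in $L^1(I_j)$ is
\[
\preceq\ep\big(\sigma_j+R^{4-n}|I_j|^{1/2}\big)\preceq\sigma_j\ep R^{1/2}=\sigma_jR^{-1/6}.
\]
On the right side, $|\ip\phi{Z_{il}}|\lesssim\sigma_j\ep$. By \eqref{LZ}, \eqref{E} and \eqref{K},
\[
\int_{I_j}|\ip\phi{\cL Z_{il}+\partial_tZ_{il}}|\preceq\sigma_j\ep+\sigma_j^{-1}\|\dot p_i\|_{L^2_t}\|K\|_{L^2_t}\preceq\sigma_j\ep(1+\nu R^{3/4})\preceq\sigma_jR^{-1/2}.
\]
By Lemma \ref{l:F}, the terms with $F_1$ and $F_2$ are $\cO(\sigma_j\nu^2)$ in $L^1(I_j)$. The term with $\zeta E$ is given by \eqref{main}, and
\[
\int_{I_j}(\sigma^2\Gamma\dot\sigma+\sigma^{\mu-1}G)\,dt\preceq\sigma_jR^{4-n}.
\]
Adding these estimates proves the proposition.
\end{proof}

\section{Non-uniqueness and uniqueness}

\subsection{Solutions with finitely many bubbles}

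\begin{prop}\label{p:fix}
There exist $\gamma$ and $j_0$ such that, for every $J\ge j_0$, some element of $\cK$ satisfies \eqref{weq}. The integer $j_0$ may be taken arbitrarily large.
\end{prop}

\begin{proof}
Given $(p,a,w)\in\cK$, let $(\phi,c)$ solve \eqref{lin}. We define a new element $(\tilde p,\tilde a,\tilde w)$ with $\tilde w:=\phi$. By Proposition \ref{p:lin}, it satisfies \eqref{K3} and \eqref{K4}.

\emph{Centers.} Put $\tilde\xi_i(t):=x_i+\int_{t_{J+1}}^t(c_{i1},\dots,c_{in})$. For $t\in I_j$, Proposition \ref{p:mod} gives
\[
|\tilde\xi_i-x_i|\le o(1)\sigma+\sum_{j'\ge j}e^{Cj'}\sigma_{j'}R_{j'}^{-1/6}=o(1)\sigma .
\]
The derivative of $\tilde\xi_i$ is $\cO(\ep)=o(1)\nu$ in $L^2(I_j)$.

\emph{Unstable modes.} Put
\[
\tilde a_i(t):=\int_t^{T_i}\exp\Big(-e_0\int_t^\tau\lambda_i^{-2}\Big)c_{i,n+1}(\tau)\,d\tau,
\]
so that $e_0\lambda_i^{-2}\tilde a_i-\dot{\tilde a}_i=c_{i,n+1}$. Multiplying this equation by $\tilde a_i$, we get
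\[
\sup_{I_j}\tilde a_i^2+\int_{I_j}\sigma^{-2}\tilde a_i^2\lesssim\tilde a_i(t_j)^2+\sigma_j^2\|c_{i,n+1}\|_{L^2(I_j)}^2 .
\]
We proceed by induction from $j=j_0$ upward. Either $\tilde a_i(t_j)=0$, or $i$ is active on $I_{j-1}$. In the latter case $|I_{j-1}|\ge\ell_{j-1}^2$ gives
\[
|\tilde a_i(t_j)|\le e^{-R}|\tilde a_i(t_{j-1})|+C\sigma_{j-1}\|c_{i,n+1}\|_{L^2(I_{j-1})}\preceq\sigma_j\ep .
\]
So the left side of \eqref{K2} for $\tilde a_i$ is $\cO(\sigma_j\ep)=o(1)\sigma_j\nu$.

\emph{Scales.} On $I_j$ put $h_i:=\lambda_i-\sigma$ and
\[
(\mathcal Mh)_i:=\frac{\dot\sigma}\sigma\big((\mu-1)h_i+\mu h_{i'}\big),\qquad\mathfrak r_i:=c_{i0}-\dot\sigma-(\mathcal Mh)_i .
\]
By \eqref{sigma}, the main term of $c_{i0}$ in Proposition \ref{p:mod} equals $\dot\sigma(1+h_i/\sigma)^{\mu-1}(1+h_{i'}/\sigma)^\mu$. Hence
\begin{equation}\label{r}
\mathfrak r_i=\big(O(\gamma^2)+o(1)\big)\dot\sigma+b_{i0}.
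\end{equation}
We define $\tilde\lambda_i:=\sigma+\tilde h_i$ by solving $\dot{\tilde h}=\mathcal M\tilde h+\mathfrak r$ successively on $I_{j_0},I_{j_0+1},\dots$.

Consider a pair $i,i'\in\cA_j$ with $j\notin i$. The functions $h_\pm:=(\tilde h_i\pm\tilde h_{i'})/2$ and $\mathfrak r_\pm:=(\mathfrak r_i\pm\mathfrak r_{i'})/2$ satisfy
\[
\dot h_+=(n-3)\frac{\dot\sigma}\sigma h_++\mathfrak r_+,\qquad\dot h_-=-\frac{\dot\sigma}\sigma h_-+\mathfrak r_- .
\]
We solve for $h_-$ forward from $h_-(t_{j+1})=0$. We then solve for $h_+$ backward from $h_+(t_j)=\tilde h_i(t_j)-h_-(t_j)$. Here $\tilde h_i(t_j)$ is known from $I_{j-1}$, and is taken to be $0$ if $j=j_0$.

In Duhamel's formula the weights are monotone powers of $\sigma$. After an integration by parts, the terms $b_{i0}$ in \eqref{r} therefore contribute $\cO(\sigma R^{-1/6})$. Since $n-3\ge2$, we obtain
\[
|h_-|\le\gamma'\sigma,\qquad|h_+|\le(\sigma/\sigma_j)^2|h_+(t_j)|+\gamma'\sigma,\qquad\gamma':=C\gamma^2+o(1).
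\]
Choose $\gamma$ small and then $j_0$ large, so that $\gamma'\le\gamma/8$. Suppose that $|\tilde h_i(t_j)|\le\gamma\sigma_j/2$. Then $|\tilde h_i|$ and $|\tilde h_{i'}|$ are at most $(\gamma/2+3\gamma')\sigma\le\gamma\sigma$ on $I_j$. At $t_{j+1}$ they are at most $(o(1)+2\gamma')\sigma_{j+1}\le\gamma\sigma_{j+1}/2$. This closes the induction. Finally, the derivative of $\tilde\lambda_i$ is $O(\dot\sigma+|c_{i0}|)$, which is $\cO(\ep)$ in $L^2(I_j)$. Thus \eqref{K1} holds.

\emph{Conclusion.} We have defined a map from $\cK$ to itself, and we check that it is weakly sequentially continuous. Along a weakly convergent sequence in $\cK$, the functions $p$ and $a$ converge uniformly, and $w$ converges in $L^2_{\rm loc}$. Hence $V$, $Z_{il}$ and $Y_{il}$ converge uniformly. The forcing $F$ is bounded in $L^2_tL^2$, and it depends on $\dot p$ only linearly, through $S_i$. So it converges weakly. Every weak limit point of $(\phi,c)$ therefore solves the limiting problem \eqref{lin}, whose solution is unique. The convergence of $\tilde p$ and $\tilde a$ follows from the linear equations defining them.

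The set $\cK$ is convex, weakly compact and weakly metrizable. By the Schauder--Tychonoff theorem the map has a fixed point. There $w=\phi$, $c_{il}=\dot p_{il}$ for $l\le n$, and $c_{i,n+1}=e_0\lambda_i^{-2}a_i-\dot a_i$. Thus \eqref{lin} becomes \eqref{weq}.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $v^J$ be the solution of \eqref{mod} on $[t_{J+1},t_{j_0}]$ given by \eqref{ansatz} and Proposition \ref{p:fix}. Let $\Sigma_0\subset\R^n$ be the closure of the set of all points $x_i$, for all $J$. For every $j$ it is covered by $2^j$ segments of length $2\ell_{j+1}$. So it has Hausdorff dimension zero, and the corresponding symmetric set $\Sigma\subset\R^d$ has dimension $d-n$.

By \eqref{A}, \eqref{z} and Lemma \ref{l:U}, the following bounds hold on $I_j$, uniformly in $J\ge j$:
\begin{equation}\label{final}
\begin{gathered}
\|v^J\|\preceq\sigma,\qquad\|v^J\|_{H^1}\preceq1,\qquad\|(|v^J|-M_j)_+\|_{\alpha+1}\preceq\nu,\\
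\|v^J\|_{L^2(|x-x_*|<2\sigma)}\ge c\sigma,\qquad\|v^J\|_{H^1(\operatorname{dist}(x,\Sigma_0)>\rho)}\preceq C_\rho\nu\quad(\rho>0).
\end{gathered}
\end{equation}
Here $M_j$ is a bound for $A$. The lower bound holds because $A\ge B_\emptyset$ and $\|z\|\preceq\sigma\nu$.

By the equation, $\partial_tv^J$ is bounded in $L^\infty(I_j;H^{-1})$. Hence a subsequence converges in $C(I_j;L^2_{\rm loc})$ for every $j$. The limit $v$ solves \eqref{mod} on $(0,t_{j_0}]$ and satisfies \eqref{final}. In particular $v\in C([0,t_{j_0}];L^2)$ with $v(0)=0$. Since $f\ge0$, the norm $\|v_-(t)\|$ is nonincreasing, and so $v\ge0$.

We now apply Lemma \ref{l:reg} twice, with $j_0$ large. First, the third bound in \eqref{final} shows that $v$ is bounded on $[\tau,t_{j_0}]\times\Omega$ for every $\tau>0$. Second, extend $v$ by zero to $t<0$. By the last bound in \eqref{final}, the lemma applies across $t=0$ with $M=0$, away from $\Sigma$. Since $\|v(t)\|\to0$, this proves (iv).

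The set $\{\eta<1\}$ has positive distance from $\Sigma_0$. By (iv) there is $T>0$ such that $v\le1$ on this set for $t\le T$. Hence $\bar u+v$ solves the original equation on $(0,T]$, and it is classical by parabolic regularity. The function $v$ is a nonnegative supersolution of the heat equation, and $v(t)\not\equiv0$ for every $t>0$ by \eqref{final}. The strong maximum principle gives $v>0$. This proves (i).

Let $2\le q\le\alpha+1$. In $D$ we interpolate between $L^2$ and $L^{\alpha+1}$. Outside $D$ we use $0\le v\le1$ and $2/q\ge n/q-\mu$. For the lower bound we use H\"older's inequality on $\{|x-x_*|<2\sigma\}$. We obtain from \eqref{final}
\[
c\,\sigma^{\frac nq-\mu}\le\|v(t)\|_{L^q(\Omega)}\le e^{Cj}\sigma^{\frac nq-\mu}\qquad(t\in I_j,\ t\le T).
\]
On $I_j$ we have $\log\sigma=-j^2+O(j)$ and $\log t=-2j^2+O(j^{3/2})$. Since $\mu/2=1/(\alpha-1)$, this proves (iii). It also proves (ii) for $2\le q<\alpha+1$. The remaining exponents follow from Lemma \ref{l:low} with $q=\max\{2,\alpha\}$. \qed

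\subsection{Proof of Theorem \ref{t:uniq}}
Here all norms are the usual ones on $\Omega\subset\R^d$. By Lemma \ref{l:low}, $u\in C([0,T];L^2\cap L^{\alpha+1})$ with $u(0)=0$. For $t>0$ the energy
\[
\mathcal E(t):=\frac12\|\nabla u\|_{L^2}^2-\frac1{\alpha+1}\|u\|_{L^{\alpha+1}}^{\alpha+1}
\]
is finite, and $\mathcal E'=-\|\partial_tu\|_{L^2}^2$. Moreover,
\[
\frac12\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2=\int_0^t\|u\|_{L^{\alpha+1}}^{\alpha+1}=o(t)\quad\text{as }t\to0 .
\]
Hence $\mathcal E\to0$ along a sequence of times tending to $0$, and $\mathcal E(t)=-\int_0^t\|\partial_tu\|_{L^2}^2$. Put $H(t):=\int_0^t\|u\|_{L^2}^2$. Then
\[
H''=(\alpha-1)\|\nabla u\|_{L^2}^2-2(\alpha+1)\mathcal E,\qquad(H')^2=\Big(2\int_0^t\!\!\int_\Omega u\,\partial_tu\Big)^2\le-4H\mathcal E .
\]
Therefore $HH''\ge\frac{\alpha+1}2(H')^2$. Suppose that $u\not\equiv0$, and let $t_*\ge0$ be the last zero of $H$. Then $H^{-(\alpha-1)/2}$ is concave on $(t_*,T]$ and tends to $+\infty$ as $t\downarrow t_*$. This is impossible. \qed

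\section{Appendix: auxiliary lemmas}

\begin{proof}[Proof of Lemma \ref{l:coer}]
The form $\mathcal Q(h):=\int(|\nabla h|^2-\alpha W^{\alpha-1}h^2)$ is a compact perturbation of the Dirichlet form on $\dot H^1(\R^n)$. On $\{\int h\psi=0\}$ it is nonnegative, and it vanishes there only on the span of $\Phi_0,\dots,\Phi_n$. Choose $Y_0,\dots,Y_n\in C_0^\infty$ with $\int Y_l\Phi_{l'}=\delta_{ll'}$, and let $Y_{n+1}=\psi$ for the moment. Then
\begin{equation}\label{Q}
\mathcal Q(h)+C\sum_l\Big(\int hY_l\Big)^2\ge c\int|\nabla h|^2 .
\end{equation}
This inequality persists, with other constants, if $\psi$ is replaced by a sufficiently close element of $C_0^\infty$. We then take linear combinations to restore the duality.

Let $\tilde h$ have mean zero on $B_\rho$. Then $\|\tilde h\|_{L^{\alpha+1}(B_\rho)}\lesssim\|\nabla\tilde h\|_{L^2(B_\rho)}$ uniformly in $\rho$. We claim that, for large $\rho$, \eqref{Q} holds for $\tilde h$ with the integrals taken over $B_\rho$ and with $c/2$ in place of $c$. Otherwise take counterexamples with $\rho\to\infty$ and $\|\nabla\tilde h\|_{L^2(B_\rho)}=1$. They have a weak limit in $\dot H^1(\R^n)$. The terms without derivatives converge because $W^{\alpha-1}\in L^{n/2}$. So the limit violates \eqref{Q}.

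Finally, write $h=\tilde h+\bar h$, where $\bar h$ is the mean of $h$. Then $|\bar h|\lesssim\rho^{-\mu}\|h\|_{L^{\alpha+1}(B_\rho)}$, $\int\tilde hY_l=O(|\bar h|)$, and $\int_{B_\rho}W^{\alpha-1}\lesssim\rho^{n-4}$. The lemma follows from $h^2\le(1+\kappa)\tilde h^2+C_\kappa\bar h^2$ with $\kappa$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:U}]
For small $b>0$, convexity and the boundedness of $W^{\alpha-2}\psi$ give
\[
0\le(W-b\psi)^\alpha-W^\alpha+\alpha W^{\alpha-1}b\psi\le Cb^2\psi .
\]
Let $b=e^{e_0s}$ with $s$ sufficiently negative. Then $W-b\psi$ is a subsolution, and $W-(b-C'b^2)\psi$ is a supersolution if $C'$ is large. We start from the subsolution at time $-k$ and let $k\to\infty$. This gives an ancient solution $U$ between the two. It is global because $0<U\le W$.

The function $h:=U-W+b\psi$ is $O(b^2\psi)$, and $\partial_sh-Lh$ is the quadratic Taylor remainder of $U^\alpha$ at $W$. Interior estimates, applied first to $U-W$ and then to $h$, bound the derivatives of $h$ by $Cb^2e^{-c|y|}$. A translation in $s$ turns $b$ into $\delta e^{e_0s}$ and gives (i).

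For a small constant $b>0$, the function $W-b\psi$ is a stationary supersolution, and it lies above $U$ at some time. The solution starting from it decreases to a steady state $0\le W_\infty<W$. Green's identity gives $\int WW_\infty(W^{\alpha-1}-W_\infty^{\alpha-1})=0$, so $W_\infty=0$. Hence, for any $\kappa>0$, there is $s_1$ with $U(s_1)\le W_\kappa:=\min\{W,\kappa\}$. Now
\[
\int_0^\infty\|e^{s\Delta_n}W_\kappa\|_{L^\infty}^{\alpha-1}ds\le\int_0^\infty\min\{\kappa^{\alpha-1},Cs^{-2}\}\,ds\to0\quad\text{as }\kappa\to0 .
\]
Let $\chi'=\chi^\alpha\|e^{s\Delta_n}W_\kappa\|_{L^\infty}^{\alpha-1}$ and $\chi(0)=1$. Then $\chi\le2$ for small $\kappa$, and $\chi e^{s\Delta_n}W_\kappa$ is a supersolution. Therefore $U(s_1+s)\le2e^{s\Delta_n}W\lesssim(1+s+|y|^2)^{-\mu}$. Rescaled interior estimates give the bound for $\nabla U$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:reg}]
The assertion is local. Away from $\operatorname{supp}\eta$, the function $v$ solves a linear equation in $\R^d$ with a bounded potential, and the local maximum estimate \cite[Chapter III]{LSU} applies. Near $\operatorname{supp}\eta$ we work in $D\subset\R^n$, where the drift is bounded. Test the equation with the usual truncations of $\chi^2|v|^{p-2}v$, where $\chi$ is a cutoff function. By the H\"older and Sobolev inequalities,
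\[
\int\chi^2|v|^{p+\alpha-1}\lesssim M^{\alpha-1}\int\chi^2|v|^p+\ep_0^{\alpha-1}\int\big|\nabla(\chi|v|^{p/2})\big|^2 .
\]
If $\ep_0$ is small, the last term can be absorbed for $2\le p\le p_0:=(n+2)(\alpha-1)$. Finitely many steps of Moser's iteration bound the local space-time $L^{p_0}$ norm of $v$ by $CS$. The potential is then locally bounded in $L^{n+2}$, and the linear estimate applies again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:low}]
We use the comparison principle on $[\tau,t]$ and let $\tau\to0$. This gives
\[
|v(t)|\le C\int_0^te^{C(t-s)}e^{(t-s)\Delta}|v(s)|^\alpha ds .
\]
So if $v$ is bounded in $L^p$ for some $p\ge\alpha$, then it is bounded in $L^{p/\alpha}$. By interpolation and iteration, $v$ is bounded in $L^1\cap L^\alpha$. Then $\partial_tv-\Delta v\in L^\infty(0,T;L^1)$, and Duhamel's formula gives $v\in C([0,T];L^1)$. The intermediate exponents follow by interpolation.
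\end{proof}

\end{document}
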